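\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{A transfer principle for sheaves and motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E18, 14F20, 14F42, 22E50}
\keywords{Transfer principle, motivic integration, jet schemes,
Greenberg transforms, affine Springer fibers}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\OO}{\mathbb{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ql}{\bar{\mathbb{Q}}_\ell}
\newcommand{\ff}{\mathbf{f}}
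\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cHom}{\mathcal{H}\mathit{om}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\el}{el}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
The transfer principle of motivic integration says that a counting
problem has the same answer over $\ZZ_p$ and over $\FF_p[[t]]$ when
$p$ is large. We prove that the varieties whose points are being
counted have the same cohomology. For almost all $p$, the Greenberg
transforms and the jet schemes of a separated scheme of finite type
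over $\ZZ$ have isomorphic motives with compact support, at every
level. The same is true of the affine Springer fibers of a split
group, with a bound on $p$ that depends only on the group. At each
fixed level, the comparison extends to categories of definable
sheaves, and it commutes with the six operations and with perverse
truncation.
\end{abstract}

\maketitle

\section*{Introduction}

A counting problem over the $p$-adic integers and the same problem
over $\FF_p[[t]]$ have the same answer once $p$ is large. This
principle goes back to Ax and Kochen \cite{AK}, and motivic
integration \cite{DL} has made it a working tool. Cunningham and
Hales \cite{CH} used it to show that certain orbital integrals count
points on varieties that do not depend on the local field. They
thereby carried a case of the fundamental lemma from positive
characteristic to characteristic zero. The general case was carried
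over by Waldspurger \cite{W}, and again in \cite{CHL} by means of
the transfer principle of Cluckers and Loeser \cite{CL}.

What these theorems carry across is a number. The arguments that one
would like to import, such as those of Goresky, Kottwitz and
MacPherson \cite{GKM1}, are about cohomology and sheaves. Both sides
of the comparison have a geometry. The solutions of a system of
equations modulo $t^N$ form a jet scheme, the solutions modulo $p^N$
form a Greenberg transform \cite{Gr}, and affine Springer fibers now
exist in mixed characteristic too \cite{Zhu,BS,Chi}. But motivic
integration compares such spaces by cutting them into pieces, and it
keeps only a class in a Grothendieck ring. That class does not
determine the Betti numbers. It does not even distinguish a line from
the disjoint union of a point and a punctured line.

This paper shows that the geometry transfers as well. For all but
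finitely many $p$, jet schemes and Greenberg transforms have
isomorphic cohomology with compact supports at every level, and even
isomorphic motives (Theorem~\ref{thm:compact}). For a split reductive
group and $p$ beyond a bound that depends only on the group, every
Witt vector affine Springer fiber has the motive of an affine
Springer fiber in equal characteristic, and conversely
(Theorem~\ref{thm:springer}). The main result,
Theorem~\ref{thm:main}, goes further at each fixed level. It matches
categories of definable sheaves on the two sides, compatibly with the
six operations and the perverse $t$-structure. In particular,
cohomology rings and intersection cohomology agree.

Our starting point is a family of valuation rings, introduced by
Bando \cite{Ba}, that joins $\FF_p[[t]]$ to $\ZZ_p$ along an affine
line. The two spaces to be compared become two fibers of one family.
The gain is that constancy along an affine line passes to extensions,
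so that the way in which pieces are glued takes care of itself.

The difficulty is that these families are in general neither smooth
nor proper, no group acts on them, and their equations involve Witt
polynomials, whose degrees grow with $p$. We need a class of sheaves
that remain constant along the family whichever operation is applied
to them. The class that works is easy to describe. A sheaf is
\emph{definable} if it is constant along every affine line on which
finitely many given polynomials have constant valuation.

Section~\ref{sec:lines} proves that this class is stable under direct
images with compact supports. This is the counterpart for sheaves of
quantifier elimination. The results are then stated in
Section~\ref{sec:statement}. Section~\ref{sec:join} joins points of
the two fibers by lines. Section~\ref{sec:duality} proves stability
under Verdier duality, by an induction that alternates resolutions of
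singularities with dilatations. The last two sections treat affine
Springer fibers and exponential sums.

There are two restrictions. In Theorem~\ref{thm:main}, unlike the
other theorems, the bound on $p$ depends on the level. In
Theorem~\ref{thm:springer} the group is split.

The closest earlier work is \cite{Ba}, which identifies the derived
Satake categories and the affine Hecke categories in the two
characteristics, for every $p$. The sheaves there are equivariant for
a group with discretely many orbits. The same family appears in the
appendix to \cite{NV}, in connection with jets of the Chevalley
morphism. Bartling and Ito \cite{BI} compare affine Springer fibers
over close local fields. Their comparison holds for every $p$, but it
requires a $p$-adic field that is highly ramified in terms of the
element, so it does not reach $\QQ_p$. The motivic fundamental lemma
of \cite{FLW} is an identity of virtual motives. As for methods, our
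elimination of a variable borrows from the cell decompositions of
Cohen and Pas \cite{Co,Pas} and from Zariski's use of iterated
discriminants \cite{Za}. The dilatations are those of N\'eron
\cite[\S3.2]{BLR}.

\tableofcontents

\section{Sheaves That Are Constant Along Lines}\label{sec:lines}

\subsection{Preliminary remarks}

Throughout, $O$ is a complete discrete valuation ring of
characteristic zero with uniformizer $\varpi$. Its residue field $k$
has odd characteristic $p$ and is finite or algebraically closed. A
statement holds \emph{for large $p$} if it holds for all $(O,\varpi)$
with $p$ beyond a bound that depends only on the schemes, polynomials
and integers named before those words. The bound never depends on the
ramification of $O$. Data over $\ZZ$ may be replaced by data over
$\ZZ[1/M]$, and then we take $p>M$.

A \emph{space} is the perfection of a separated scheme of finite type
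over a perfect field containing $k$. Affine spaces over such a field
are understood to be perfected. For a scheme $Y$ over $\ZZ$, we write
$Y_k$ for the perfection of $Y\otimes k$. A \emph{trivial bundle} is
a morphism isomorphic to a projection $Y\times\Aff^d\to Y$.

For a space $X$, the symbol $D(X)$ stands for either of the following
categories, and $\Lambda$ for its unit object.
\begin{itemize}
\item The \emph{$\ell$-adic case}: $D^b_c(X,\Lambda)$, where
$\Lambda$ is $\FF_\ell$, $\ZZ_\ell$ or $\Ql$, and $\ell\ne p$.
\item The \emph{motivic case}: constructible Beilinson motives, that
is, motives with rational coefficients.
\end{itemize}
Both are insensitive to universal homeomorphisms, and so make sense
for spaces. We use the following properties. In the motivic case they
are found in \cite[\S\S2.4, 4.3, 14.3, 15.2]{CD}.
\begin{itemize}
\item[(D1)] There are six operations, with base change and the
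projection formula for $g_!$, localization triangles, and biduality.
\item[(D2)] If $a$ is a trivial bundle of relative dimension $d$,
then $a^!\cong a^*(d)[2d]$, and $a_!a^!\to\mathrm{id}$ is an
isomorphism.
\item[(D3)] A morphism is an isomorphism if its pullback to every
geometric point is one.
\end{itemize}
If $i:Z\to X$ is locally closed and $K\in D(X)$, we put
$K_Z=i_!i^*K=K\otimes\Lambda_Z$. An object on the affine line over a
field is \emph{constant} if it is pulled back from that field.

\begin{lemma}\label{lem:bundle}
Let $a:Y\times\Aff^d\to Y$ be the projection.
\begin{enumerate}
\item The functor $a^*$ is fully faithful, and its essential image is
closed under cones and direct summands.
\item An object $K$ lies in this image if its pullback is constant
along every morphism from an affine line to a geometric fiber of $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (D2), $a^*$ is fully faithful, and its image consists of the
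objects $K$ for which the unit $K\to a^!a_!K$ is an isomorphism. This
gives (1). The unit commutes with base change on $Y$, so by (D3) the
condition can be tested on geometric fibers. This gives (2) when
$d=1$. In general, the case $d=1$ shows that $K$ is the pullback of
its restriction to a hyperplane $Y\times\Aff^{d-1}$, and we conclude
by induction.
\end{proof}

\subsection{A family of valuation rings}

Let $B$ be the affine line over $k$, with coordinate $\xi$. For a
perfect $k[\xi]$-algebra $R$, put $W_O(R)=W(R)\otimes_{W(k)}O$ and
\[
\OO(R)=W_O(R)[[t]]/(\varpi-[\xi]t).
\]
This is the restriction to a line of the family in
\cite[\S2.2]{Ba}. If $\xi=0$ in $R$, then $\OO(R)=R[[t]]$. If
$\xi=1$, then $\OO(R)=W_O(R)$, with $t=\varpi$.

The sequence $t,\ \varpi-[\xi]t$ is regular in $W_O(R)[[t]]$. It
follows that $t$ is not a zero divisor in $\OO(R)$, that $\OO(R)$ is
$t$-adically complete, and that $\OO(R)/t=R$. So every element of
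$\OO(R)[1/t]$ has a unique expansion $\sum[a_i]t^i$ with $a_i\in R$.
Its order $\ord$ is the least $i$ with $a_i\neq0$, and its angular
component $\ac$ is that coefficient. We put $\ord0=\infty$ and
$\ac0=0$. If $R$ is a domain, then so is $\OO(R)$, the function
$\ord$ is a valuation, and $\ac$ is multiplicative. In that case the
units of $\OO(R)[1/t]$ are the elements whose angular component is a
unit of $R$.

Let $X$ be a separated scheme of finite type over $\ZZ[t]$, and let
$N\ge1$. Put
\[
X_N(R)=X(\OO(R)/t^N).
\]
For the affine line we write $\OO_N$. The expansions identify $\OO_N$
with $B\times\Aff^N$. If $X$ is closed in $\Aff^n$, then $X_N$ is
closed in the $n$-fold fiber product $\OO_N^n$ over $B$. By gluing,
$X_N$ is a space over $B$ for every $X$. A scheme over $\ZZ$ is
regarded as a scheme over $\ZZ[t]$ by base change.

The letter $b$ always denotes $0$ or $1$, and a superscript $b$
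denotes restriction to the fiber $\xi=b$. Thus $X_N^0$ is the
perfection of a jet scheme and $X_N^1$ is the perfection of a
Greenberg transform:
\[
X_N^0(k)=X(k[t]/t^N),\qquad X_N^1(k)=X(O/\varpi^N).
\]

\subsection{Definable objects}

A \emph{line ring} is a ring $R=\kappa[s]^{\perf}$, where $\kappa$ is
an algebraically closed extension of $k$, together with an arbitrary
element $\xi\in R$. Note that $R^\times=\kappa^\times$. We call an
element of $\OO(R)[1/t]$ \emph{steady} if it is zero or a unit.
Equivalently, its angular component lies in $\kappa$. A steady
element has the same order and the same angular component at all
points of $\Spec R$. The factors of a nonzero steady product are
steady.

Boldface letters denote finite sets of polynomials with coefficients
in $\ZZ[t]$.

\begin{definition}
Let $\ff\subset\ZZ[t][x_1,\dots,x_n]$. An \emph{$\ff$-line} is a
point $x\in\OO(R)^n$, where $R$ is a line ring, such that $f(x)$ is
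steady for all $f\in\ff$. An object $K\in D(\OO_N^n)$ is
\emph{$\ff$-definable} if $x^*K$ is constant for every $\ff$-line
$x$. An object on the fiber over $b$ is $\ff$-definable if the same
holds for the $\ff$-lines with $\xi=b$.

Affine schemes $X$ come with a closed embedding in some $\Aff^n$. An
object on $X_N$ or $X_N^b$ is $\ff$-definable if its extension by
zero is. These objects form full subcategories $D_\ff(X_N)$ and
$D_\ff(X_N^b)$.
\end{definition}

These categories grow with $\ff$. They are closed under tensor
products and Tate twists, and by Lemma~\ref{lem:bundle} under cones
and summands. If $g$ is a polynomial map and $K$ is $\ff$-definable,
then $g^*K$ is $(\ff\circ g)$-definable. An object of level $N$ is
$\ff$-definable if and only if its pullback to a higher level is.

\begin{example}\label{ex:basic}
Let $Z\subset\OO_N^n$ be locally closed, and suppose that it is a
Boolean combination of sets $\{f\equiv0\bmod t^m\}$ with $f\in\ff$
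and $m\le N$. An $\ff$-line either lies in $Z$ or misses it, so
$\Lambda_Z$ is $\ff$-definable. Suppose further that
$f_1,\dots,f_c\in\ff$ vanish on $Z$ modulo $t^{m_1},\dots,t^{m_c}$,
with $m_i<N$. The coefficients of $t^{m_i}$ in $f_i$ define a
morphism $r:Z\to\Aff^c_k$, which is constant on $\ff$-lines. So the
extension by zero of $r^*L$ is $\ff$-definable for \emph{every}
$L\in D(\Aff^c_k)$. We call these objects \emph{basic}. They are the
sheaves that correspond to the special formulas of \cite[\S7.3]{CH}.
\end{example}

\subsection{Roots}

For $d\ge1$, write $\sum_{i=0}^da_iz^i=a_d\prod_i(z-c_i)$. The
expression
\[
\Delta_d(a_0,\dots,a_d;w)=a_d^{2d-2}\prod_{i\ne j}(w-c_i+c_j)
\]
is a polynomial in $a_0,\dots,a_d,w$ with integer coefficients.

\begin{definition}
Let $R=\kappa[s]^\perf$ be a line ring. A polynomial
$P=\sum a_iz^i\in\OO(R)[z]$ of degree $d$, with $1\le d<p$, is
\emph{equisingular} if $P(0)=0$ and all coefficients of $P$ and of
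$\Delta_d(a_0,\dots,a_d;w)$ are steady.
\end{definition}

Fix such a polynomial in this subsection and the next. Put $e=d!$ and
\[
\OO'=\OO(R)[\tau]/(\tau^e-t),\qquad \FF'=\OO'[1/t].
\]
Elements of $\FF'$ have unique expansions $\sum[u_i]\tau^i$. So
order, angular component and steadiness extend to $\FF'$, with
$\ord\tau=1/e$. We write $t^{i/e}$ for $\tau^i$.

\begin{lemma}\label{lem:roots}
We have $P=a_d\prod_{i=1}^d(z-c_i)$ with $c_i\in\FF'$, and all the
differences $c_i-c_j$ are steady.
\end{lemma}

\begin{proof}
Let $\Omega$ be an algebraic closure of the fraction field of $R$.
The field $\OO(\Omega)[1/t]$ is complete and discretely valued, with
algebraically closed residue field. Since $d<p$, the roots $c_i$ lie
in its extension $E$ generated by $\tau$. The inclusion
$\FF'\subset E$ preserves $\ord$ and $\ac$. A nonzero difference
$\delta=c_i-c_j$ is a root of $\Delta_d$. The terms of least order in
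this equation show that $\ac\delta$ is a root of a nonzero polynomial
over $\kappa$. Hence $\ac\delta\in\kappa$.

It remains to show that $c_i\in\FF'$. We prove by induction on $m$
that every monic $Q\in\FF'[z]$ of degree $m\ge1$ that divides $P$ in
$E[z]$ splits over $\FF'$. Since $m<p$, the mean $c$ of the roots of
$Q$ lies in $\FF'$. If the roots are all equal, they equal $c$.
Otherwise let $\rho$ be the least order of a difference of roots of
$Q$. The roots of $\tilde Q(w)=t^{-m\rho}Q(c+t^\rho w)$ are the
elements
\[
\frac1m\sum_jt^{-\rho}(c_i-c_j),
\]
where $c_i$ and $c_j$ run over the roots of $Q$. They are integral,
their residues lie in $\kappa$, and these residues are not all equal.
So $\tilde Q\in\OO'[w]$, and its reduction is a product of two
coprime monic polynomials of positive degree in $\kappa[w]$. The ring
$\OO'$ is $\tau$-adically complete, so Hensel's lemma lifts this
factorization. The induction hypothesis applies to the two resulting
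factors of $Q$.
\end{proof}

\subsection{Balls}

Let $c\in\OO(R)$ and let $j\ge0$ be an integer. We call $(c,j)$
\emph{admissible} if each $c_i-c$ is steady or has order $\ge j$. We
call it \emph{centered} if each $c_i-c$ is steady or has order $>j$.
Since $0$ is a root of $P$, the pair $(0,0)$ is admissible.

\begin{lemma}\label{lem:balls}
\leavevmode
\begin{enumerate}
\item Let $(c,j)$ be admissible. Let $a\in R$ be the mean of the
residues of those $t^{-j}(c_i-c)$ that are integral, or $0$ if there
are none. Then $(c+[a]t^j,j)$ is centered.
\item Let $(c,j)$ be centered and let $w\in\kappa$. Then
$(c+[w]t^j,j+1)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:roots}, the residues differ from one another,
and hence from $a$, by elements of $\kappa$. The elements $c_i-c$ of
order $<j$ keep their leading terms.

(2) Put $c'=c+[w]t^j$. The pair $(c',j)$ is again centered. So we
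need only treat a root $c_i$ for which $\rho=\ord(c_i-c')$ lies
strictly between $j$ and $j+1$. Let $\zeta\in\kappa$ be a primitive
$e$th root of unity, and let $\sigma$ be the automorphism of $\FF'$
over $\OO(R)$ with $\sigma\tau=[\zeta]\tau$. Then $\sigma c_i$ is a
root of $P$. Since $\sigma c'=c'$ and $\zeta^{e\rho}\ne1$,
\[
\ac(\sigma c_i-c_i)=(\zeta^{e\rho}-1)\ac(c_i-c').
\]
The left side lies in $\kappa$, so $c_i-c'$ is steady.
\end{proof}

\subsection{Elimination of a variable}

Let $\ff\subset\ZZ[t][x_1,\dots,x_n,z]$. For a subset
$\bg\subset\ff$, write
\[
P_\bg=z\prod_{f\in\bg}f=\sum_ia_{\bg,i}\,z^i.
\]
Let $d(\ff)$ be the largest degree in $z$ of any $P_\bg$. Let
$\el(\ff)\subset\ZZ[t][x_1,\dots,x_n]$ consist of all the $a_{\bg,i}$
and all the coefficients of
$\Delta_d(a_{\bg,0},\dots,a_{\bg,d};w)$, for $1\le d\le d(\ff)$.

Assume that $p>d(\ff)$, and let $x$ be an $\el(\ff)$-line over $R$.
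Let $\bg$ be the set of $f\in\ff$ for which the polynomial
$f(x,\cdot)$ is nonzero, and put $P_x=P_\bg(x,\cdot)$. By
construction $P_x$ is equisingular. Let $c_i$ be its roots.

\begin{lemma}\label{lem:lift}
Let $R\to R'$ be a homomorphism of $k[\xi]$-algebras to a line ring,
and let $z\in\OO(R')$. If all $z-c_i$ are steady, then $(x,z)$ is an
$\ff$-line.
\end{lemma}

\begin{proof}
Each nonzero $f(x,\cdot)$ divides $P_x$. Its leading coefficient is
therefore a unit of $\OO(R)[1/t]$, and its value at $z$ is this unit
times a product of some of the $z-c_i$.
\end{proof}

\begin{theorem}\label{thm:elim}
Assume that $p>d(\ff)$. Let $N\ge1$, and let
$\pr:\OO_N^{n+1}\to\OO_N^n$ forget $z$. If $K$ is $\ff$-definable,
then $\pr_!K$ is $\el(\ff)$-definable.
\end{theorem}

\begin{proof}
Fix an $\el(\ff)$-line $x$ over $R=\kappa[s]^\perf$. Let $L$ be the
pullback of $K$ to $\Spec R\times_B\OO_N$, and let $\pi$ be the
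projection to $\Spec R$. By base change, $x^*\pr_!K=\pi_!L$. For a
pair $(c,j)$ that is admissible for $P_x$, with $j\le N$, let
$E(c,j)$ be the closed subspace $z\equiv c\bmod t^j$. We show by
descending induction on $j$ that $\pi_!L_{E(c,j)}$ is constant. The
case $(c,j)=(0,0)$ is the theorem.

By Lemma~\ref{lem:balls}(1) we may assume that $(c,j)$ is centered.
The residues of those $t^{-j}(c_i-c)$ that are integral then form a
finite subset $\Sigma$ of $\kappa$. Let $R'$ be a line ring over a
field $\kappa'\supset\kappa$, with a homomorphism $R\to R'$ of
$\kappa[\xi]$-algebras. Suppose that $z\in\OO(R')$ satisfies
\begin{equation}\label{eq:generic}
z\equiv c+[w]t^j\bmod t^{j+1},\qquad w\in\kappa'\setminus\Sigma.
\end{equation}
Then every $z-c_i$ is a unit, and $(x,z)$ is an $\ff$-line by
Lemma~\ref{lem:lift}.

If $j=N$, then $E(c,j)$ is a copy of $\Spec R$. It is the reduction
of the $\ff$-line $(x,c+[w]t^N)$, for any
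$w\in\kappa\setminus\Sigma$. So $L$ is constant on it.

If $j<N$, write $z=c+\sum_{i=j}^{N-1}[w_i]t^i$ on $E(c,j)$. The open
subspace where $w_j\notin\Sigma$ is $U\times\Aff^{N-j}$. Here
$U=\Aff^1_\kappa\setminus\Sigma$ has coordinate $w_j$, and the second
factor has coordinates $s,w_{j+1},\dots,w_{N-1}$. Every line in a
geometric fiber over $U$ lifts to a point $z$ as in
\eqref{eq:generic}. By Lemma~\ref{lem:bundle}(2), the restriction of
$L$ to the open subspace is pulled back from $U$. By base change, its
direct image under $\pi_!$ is constant. The complement is the
disjoint union of the $E(c+[w]t^j,j+1)$ for $w\in\Sigma$. These pairs
are admissible by Lemma~\ref{lem:balls}(2), so their contributions
are constant by induction. The localization triangle and
Lemma~\ref{lem:bundle}(1) complete the proof.
\end{proof}

\begin{corollary}\label{cor:push}
Let $\ff\subset\ZZ[t][x_1,\dots,x_n]$, and let $g:\Aff^n\to\Aff^m$ be
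a polynomial map over $\ZZ[t]$. There is a set $\ff'$ such that the
following hold for large $p$, for all $N'\ge N\ge1$ and all
$K\in D_\ff(\OO_{N'}^n)$.
\begin{enumerate}
\item The direct image $g_!K$ along $\OO_{N'}^n\to\OO_N^m$ is
$\ff'$-definable.
\item The direct image $\pi_!K$ along $\pi:\OO_{N'}^n\to B$ is
constant.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\Gamma\subset\OO_{N'}^{n+m}$ be the set
$y\equiv g(x)\bmod t^N$. The pullback of $g_!K$ to level $N'$ is
$\pr_{y!}((\pr_x^*K)_\Gamma)$. Apply Example~\ref{ex:basic}, and then
apply Theorem~\ref{thm:elim} $n$ times.

(2) By the same theorem, $\pi_!K$ is $\ff_0$-definable for a set
$\ff_0\subset\ZZ[t]$ that depends only on $\ff$. Suppose that $p$
does not divide the lowest nonzero coefficient of any nonzero member
of $\ff_0$. Then every line in $B$ is an $\ff_0$-line, and
Lemma~\ref{lem:bundle}(2) applies to $B\to\Spec k$.
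\end{proof}

Part (1) applies to any map $X_N\to Y_N$ between affine schemes that
is given by polynomials, since it commutes with extension by zero.

\section{Statement of Results}\label{sec:statement}

\subsection{Notation}

In this section $k$ is finite. For a space $X$ over $k$ and
$K\in D(X)$, let $R\Gamma(X,K)$ and $R\Gamma_c(X,K)$ be the two
direct images of $K$ in $D(k)$. We omit $K$ when $K=\Lambda$. In the
$\ell$-adic case, an isomorphism in $D(k)$ gives isomorphisms of the
cohomology groups over $\bar k$ that commute with Frobenius. In the
motivic case, $R\Gamma_c(X)$ is the dual of Voevodsky's motive with
compact support.

\begin{definition}
Points $x^0\in k[[t]]^n$ and $x^1\in O^n$ have \emph{the same
$\ff$-type} if $f(x^0)$ and $f(x^1)$ have the same order and the same
angular component for all $f\in\ff$. Here $t$ acts on $O$ as
$\varpi$.
\end{definition}

\subsection{Cohomology with compact supports}

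\begin{theorem}\label{thm:compact}
Let $X$ be a separated scheme of finite type over $\ZZ[t]$. For large
$p$ and all $N\ge1$, there is a canonical isomorphism
\[
R\Gamma_c(X_N^0)\cong R\Gamma_c(X_N^1)\quad\text{in } D(k).
\]
\end{theorem}

\begin{proof}
Cover $X$ by finitely many affine open sets $U_i$. The part of
$(U_i)_N$ that lies in no earlier $(U_j)_N$ is cut out by the
vanishing modulo $t$ of finitely many polynomials, which do not
depend on $N$. By Example~\ref{ex:basic} and
Corollary~\ref{cor:push}(2), the object $\pi_!\Lambda$ attached to
$\pi:X_N\to B$ is an iterated extension of constant objects. So it is
constant, and its fibers at $0$ and $1$ are canonically isomorphic.
\end{proof}

There is also a version with parameters and coefficients.

\begin{theorem}\label{thm:family}
For every $\ff\subset\ZZ[t][y_1,\dots,y_m,x_1,\dots,x_n]$ there is
$\ff'\subset\ZZ[t][y_1,\dots,y_m]$ such that the following hold for
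large $p$.
\begin{enumerate}
\item Every point of $O^m$ has the same $\ff'$-type as some point of
$k[[t]]^m$, and conversely.
\item Let $y^0$ and $y^1$ have the same $\ff'$-type. For all $N$ and
all $K\in D_\ff(\OO_N^{m+n})$, the restrictions of $K$ to the fibers
over $y^0$ and $y^1$ have isomorphic $R\Gamma_c$.
\end{enumerate}
\end{theorem}

\begin{proof}
See the end of Section~\ref{sec:join}.
\end{proof}

\subsection{The six operations}

We come to the main result.

\begin{theorem}\label{thm:main}
Let $X$ be an affine scheme of finite type over $\ZZ[t]$, and let
$N\ge1$. For every $\ff$ there is $\ff'\supset\ff$ such that, for
large $p$, there are fully faithful triangulated functors
\[
\cT:D_\ff(X_N^b)\longrightarrow D_{\ff'}(X_N^{1-b})\qquad(b=0,1)
\]
with the following properties.
\begin{enumerate}
\item They are compatible with enlarging $\ff$, and $\cT\circ\cT$ is
isomorphic to the inclusion.
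\item $\cT(K^b)\cong K^{1-b}$ for all $K\in D_\ff(X_N)$. In
particular, $\cT$ takes a basic object to the basic object given by
the same formula.
\item $\cT$ commutes with $\otimes$, with $\cHom$ and with Verdier
duality. It commutes with $g^*$, $g_*$, $g_!$ and $g^!$ for any given
morphism $g$ of affine schemes of finite type over $\ZZ[t]$. It
preserves $R\Gamma$ and $R\Gamma_c$.
\item If $\Lambda$ is $\FF_\ell$ or $\Ql$, then $\cT$ commutes with
ordinary and perverse truncation. If $\Lambda=\Ql$, it takes pure
complexes to pure complexes of the same weight.
\end{enumerate}
\end{theorem}

\begin{proof}
The proof occupies Section~\ref{sec:duality}.
\end{proof}

To say that $\cT$ commutes with an operation means the following. The
operation takes $\ff$-definable objects to $\bg$-definable objects,
for a set $\bg$ that depends only on $\ff$, on $N$, and on the
schemes and morphisms involved. For large $p$, it intertwines the
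functors attached to $\ff$ and to $\bg$. The composite in (1) is
understood in the same way. Thus any fixed finite sequence of
operations, applied to basic objects, gives matching results on the
two sides.

\begin{corollary}\label{cor:IH}
Let $X$ and $N$ be as in Theorem~\ref{thm:main}. For large $p$, the
spaces $X_N^0\otimes\bar k$ and $X_N^1\otimes\bar k$ have isomorphic
cohomology rings with coefficients in $\ZZ_\ell$, and isomorphic
intersection cohomology with coefficients in $\FF_\ell$ or $\Ql$. The
isomorphisms commute with Frobenius.
\end{corollary}

\begin{proof}
See Section~\ref{sec:perverse}.
\end{proof}

\subsection{Affine Springer fibers}

Let $G$ be a split reductive group over $\ZZ$. Let $V$ be a
representation of $G$ with a $\ZZ$-basis $e_1,\dots,e_n$ of weight
vectors. Put $LG(R)=G(\OO(R)[1/t])$ and $L^+G(R)=G(\OO(R))$, and let
$I\subset L^+G$ be the standard Iwahori subgroup. Let $\cP$ be $L^+G$
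or $I$, and let $\cV=\bigoplus_jt^{m_j}\OO e_j$ be a $\cP$-stable
lattice. For $\gamma^0\in V(k[[t]])$ or $\gamma^1\in V(O)$, put
\[
\cX_{\gamma^b}=\{g\cP\in(LG/\cP)^b\mid g^{-1}\gamma^b\in\cV\}.
\]
When $V=\Lie G$ and $\cV=\Lie\cP$, these are the affine Springer
fibers of Kazhdan and Lusztig (for $b=0$, up to perfection) and their
Witt vector analogues (for $b=1$).

\begin{theorem}\label{thm:springer}
Given $G$ and $V$, there is a finite set $\ff$ of polynomials on $V$,
with coefficients in $\ZZ$, such that the following hold for large
$p$ and for all $\cP$ and $\cV$.
\begin{enumerate}
\item Every $\gamma^1$ has the same $\ff$-type as some $\gamma^0$,
and conversely.
\item Let $\gamma^0$ and $\gamma^1$ have the same $\ff$-type. For
every closed finite union $S$ of Schubert cells, there is an
isomorphism
\[
R\Gamma(\cX_{\gamma^0}\cap S)\cong R\Gamma(\cX_{\gamma^1}\cap S)
\quad\text{in } D(k).
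\]
These isomorphisms respect cup products and inclusions $S\subset S'$.
In particular, $\cX_{\gamma^0}$ and $\cX_{\gamma^1}$ have the same
$\ell$-adic homology, with the same action of Frobenius.
\end{enumerate}
The same holds for any finite set that contains $\ff$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:springer}.
\end{proof}

The bound on $p$ does not depend on the depth of $\gamma^b$. As an
illustration, we carry one geometric theorem over to the good regular
elements of \cite{CH}.

\begin{corollary}
Let $G$ be semisimple. For large $p$, if $\gamma^1\in(\Lie G)(O)$ is
regular semisimple and all its root values have the same valuation,
then the Witt vector affine Springer fibers $\cX_{\gamma^1}$ have
pure homology.
\end{corollary}

\begin{proof}
Add the coefficients of the characteristic polynomial of $\ad\gamma$
to $\ff$, and choose $\gamma^0$ of the same type as $\gamma^1$. The
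two characteristic polynomials have the same Newton polygon. So
$\gamma^0$ is regular semisimple and equivalued, and $\cX_{\gamma^0}$
has pure homology by \cite{GKM2}.
\end{proof}

\subsection{Exponential sums}

Take $\Lambda=\Ql$. Let $\psi$ be a character of $O/\varpi^N$ that is
nontrivial on $\varpi^{N-1}O$. Through the Lang isogeny it defines a
rank one local system $\cL^1$ on $\OO_N^1$. Let $\cL^0$ be the local
system on $\OO_N^0$ defined by the character
$\sum a_it^i\mapsto\psi([a_{N-1}]\varpi^{N-1})$.

\begin{theorem}\label{thm:exp}
Let $h$ be a function on an affine scheme $X$ of finite type over
$\ZZ[t]$. For large $p$ and all $N$, $\psi$ and $i$, the two groups
$H^i_c(X_N^b\otimes\bar k,h^*\cL^b)$ have the same dimension and the
same Frobenius weights, counted with multiplicity.
\end{theorem}

\begin{proof}
See Section~\ref{sec:exp}.
\end{proof}

The eigenvalues themselves differ in general, as one sees when $X$ is
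a point and $h=1$.

\subsection{Relation to the numerical transfer principle}

\begin{remark}
Take alternating sums of traces of Frobenius in
Theorem~\ref{thm:family}, with $K$ basic. One finds that the volumes
of the sets in Example~\ref{ex:basic} depend on the local field only
through its residue field. This is the kind of conclusion reached in
\cite[\S7]{CH} and \cite{CL}. Those results control alternating sums
only. They identify the individual cohomology groups, up to
semisimplification, when purity is known on both sides. We make no
such assumption.
\end{remark}

\begin{remark}
Some primes must be excluded. Let $X$ be given by $x^3=1$, and let
$O=\ZZ_3$. Then $X_N^0$ has dimension $\lfloor2N/3\rfloor$, while
$X_N^1$ has dimension $1$ for all $N\ge2$.
\end{remark}

\begin{remark}
The polynomials and bounds in Theorems~\ref{thm:compact},
\ref{thm:family}, \ref{thm:springer} and~\ref{thm:exp} come from
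iterating the operation $\el$. They are computable, though far from
optimal, and the proofs use no resolution of singularities. We do not
know whether the bound in Corollary~\ref{cor:IH} can be made
independent of $N$.
\end{remark}

\section{Joining Points of the Same Type}\label{sec:join}

\subsection{Sections}

Put $R_0=k[\xi]^\perf$ and $R=\bar k[\xi]^\perf$. An
\emph{$\ff$-section} is a point $x\in\OO(R_0)^n$ that becomes an
$\ff$-line over $R$. Its \emph{endpoints} $x^0\in k[[t]]^n$ and
$x^1\in O^n$ have the same $\ff$-type. If $K$ is $\ff$-definable,
then $x^*K\in D(B)$ is constant by Lemma~\ref{lem:bundle}(2). So the
pullbacks of $K$ to the two endpoints are isomorphic in $D(k)$.

\begin{lemma}\label{lem:section}
Let $\ff\subset\ZZ[t][x_1,\dots,x_n,z]$, and assume that $p>d(\ff)$.
Let $x$ be an $\el(\ff)$-section. Fix one value of $b$, and let $z^b$
be an element of $k[[t]]$ if $b=0$, or of $O$ if $b=1$. Then there is
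an $\ff$-section $(x,z)$ such that $z$ has the endpoint $z^b$.
\end{lemma}

\begin{proof}
We construct elements $c^{(j)}\in\OO(R_0)$ such that $(c^{(j)},j)$ is
admissible for $P_x$ and the endpoint of $c^{(j)}$ at $b$ is
congruent to $z^b$ modulo $t^j$. Take $c^{(0)}=0$. Given $c^{(j)}$,
let $a$ be the mean in Lemma~\ref{lem:balls}(1). The Galois group of
$\bar k/k$ acts on $\FF'$, fixes $\tau$ and $c^{(j)}$, and permutes
the roots. Hence $a\in R_0$. Put
\[
c^{(j+1)}=c^{(j)}+[a]t^j+[w]t^j,
\]
where $w\in k$ is chosen to give the required congruence at $b$. The
pair $(c^{(j+1)},j+1)$ is admissible by Lemma~\ref{lem:balls}.

Let $z$ be the limit of the $c^{(j)}$. If $z-c_i\neq0$, it has order
$<j$ for some $j$. It then has the same leading term as
$c^{(j)}-c_i$, which is steady. Now apply Lemma~\ref{lem:lift}.
\end{proof}

\subsection{Two endpoints}

\begin{proposition}\label{prop:join}
For every $\ff\subset\ZZ[t][x_1,\dots,x_n]$ there is a set $\ff^+$ in
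the same ring such that the following hold for large $p$.
\begin{enumerate}
\item Every point of $k[[t]]^n$ or of $O^n$ is an endpoint of an
$\ff$-section.
\item Two points of the same $\ff^+$-type are the endpoints of an
$\ff$-section.
\end{enumerate}
If $\ff$ does not involve $t$, then neither does $\ff^+$.
\end{proposition}

\begin{proof}
We use induction on the number of variables. With no variables, both
parts hold for large $p$, as in the proof of
Corollary~\ref{cor:push}(2). The induction step for (1) is
Lemma~\ref{lem:section}.

For (2), call the last variable $z$. Let $\bh$ consist of $\ff$, of
$\el(\ff)$, and of the polynomials $P_\bg$ for $\bg\subset\ff$
together with all their derivatives in $z$. Put
$\ff^+=\bh\cup\el(\bh)^+$. Let $(x^0,z^0)$ and $(x^1,z^1)$ have the
same $\ff^+$-type. By induction, $x^0$ and $x^1$ are the endpoints of
an $\el(\bh)$-section $x$. By Lemma~\ref{lem:section}, there is an
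$\bh$-section $(x,z)$ in which $z$ has the endpoint $z^0$. Let
$y\in O$ be the other endpoint of $z$. Every member of $\bh$ has the
same order and angular component at $(x^1,y)$ as at $(x^1,z^1)$. If
$y=z^1$, we are done. So assume that $\delta=z^1-y$ is nonzero, of
order $m$.

Since $\el(\ff)\subset\bh$, we may form the polynomial $P_x$ attached
to $\ff$, with roots $c_i$. Its coefficients are steady, so its
specialization $P\in O[z]$ at $\xi=1$ is nonzero. Choose $\mu$ so
that
\[
Q(w)=\varpi^{-\mu}P(y+\delta w)
\]
is integral, with nonzero reduction $\bar Q$. Suppose that $\bar Q$
has degree $r\ge1$. Since $r<p$, its derivative of order $r-1$ has
degree one. So $Q^{(r-1)}(0)$ and $Q^{(r-1)}(1)$ have different
residues. But these two elements are $\varpi^{-\mu}\delta^{r-1}$
times $P^{(r-1)}(y)$ and $P^{(r-1)}(z^1)$. They therefore have the
same order and angular component, which is a contradiction.

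Thus $\bar Q$ is constant, and $\ord(y-c)<m$ for every root $c$ of
$P$. In particular the steady element $P_x(z)$ is nonzero, so each
$z-c_i$ is a unit. The order of a unit can be read off at $\xi=1$, so
$\ord(z-c_i)<m$. Write $\delta=\sum_{j\ge m}[\delta_j]\varpi^j$, and
put
\[
z'=z+\sum_{j\ge m}[\xi\delta_j]t^j.
\]
Each $z'-c_i$ is still a unit, so $(x,z')$ is an $\ff$-section by
Lemma~\ref{lem:lift}. The endpoints of $z'$ are $z^0$ and $z^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Theorem~\ref{thm:elim}, the object $\pr_{y!}K$ is
$\ff_1$-definable, for a set $\ff_1$ that depends only on $\ff$. Take
$\ff'=\ff_1^+$. Part (1) is Proposition~\ref{prop:join}(1) for
$\ff'$. For (2), join $y^0$ and $y^1$ by an $\ff_1$-section. The
pullbacks of $\pr_{y!}K$ to its endpoints are isomorphic, and by base
change they are the two objects in question.
\end{proof}

\section{Duality}\label{sec:duality}

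\subsection{Transverse objects}

For a space $\pi:X\to B$, put $\DD K=\cHom(K,\pi^!\Lambda)$. Since
$B$ is smooth, this is Verdier duality up to a twist and a shift. On
the fibers $X^b$, the symbol $\DD$ denotes Verdier duality over $k$.
There is a natural exchange map
\begin{equation*}
(\DD K)^b\longrightarrow\DD(K^b).
\end{equation*}
We call $K$ \emph{transverse} if it is an isomorphism for $b=0,1$.
The exchange map is compatible with the isomorphisms
$\DD q_!\cong q_!\DD$ for proper $q$ and $\DD a^*\cong a^!\DD$ for
smooth $a$. This gives the usual permanence properties.
\begin{itemize}
\item[(T1)] Transverse objects form a triangulated subcategory, and
transversality is local on $X$.
\item[(T2)] Proper direct images of transverse objects are
transverse.
\item[(T3)] If $a$ is a trivial bundle over $X$, then $a^*K$ is
transverse if and only if $K$ is.
\item[(T4)] An object on $Y\times B$ that is pulled back from $Y$ is
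transverse.
\end{itemize}

\begin{lemma}\label{lem:resolution}
Let $Z$ be a separated scheme of finite type over $\ZZ$. There are an
integer $M$ and finitely many proper morphisms $g:Y'\to Z[1/M]$, with
$Y'$ smooth over $\ZZ[1/M]$, with the following property. For $p>M$,
the object $\Lambda\in D(Z_k)$ lies in the triangulated subcategory
generated by the objects $g_!\Lambda$.
\end{lemma}

\begin{proof}
We use induction on $\dim Z_\QQ$. If $Z_\QQ$ is empty, then so is
$Z[1/M]$ for some $M$. Otherwise, resolve the singularities of the
reduced scheme underlying $Z_\QQ$ \cite{Hi}, and spread out. We get a
proper $g:Y'\to Z[1/M]$ with $Y'$ smooth, which is an isomorphism of
reduced schemes away from a closed subset $Z'$. The generic fibers of
$Z'$ and $g^{-1}(Z')$ have smaller dimension than $Z_\QQ$. Apply the
induction hypothesis to both, and use the localization triangles on
$Z_k$ and $Y'_k$.
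\end{proof}

\subsection{Dilatations}

Let $Y$ be an affine scheme with an \'etale morphism
$\epsilon:Y\to\Aff^m$ over some $\ZZ[1/M]$. Let
$h\in\mathcal O(Y)[t]$, and let $0\le\nu\le N$.

\begin{definition}
An object $K\in D(Y_N)$ is \emph{adapted to $(h,\nu)$} if
\begin{enumerate}
\item it vanishes on the closed set $\{h\equiv0\bmod t^\nu\}$, and
\item $y^*K$ is constant whenever $R=\kappa[s]^\perf$ is a line ring,
$y\in Y(\OO(R))$ reduces modulo $t$ to a point of $Y(\kappa)$, and
$h(y)$ is steady.
\end{enumerate}
For an object on $Y_N^b$ we make the same definition, using the line
rings with $\xi=b$.
\end{definition}

\begin{proposition}\label{prop:dilate}
Given $Y$, $h$, $\nu$ and $N$, there is a set $\ff$ such that the
following hold for large $p$.
\begin{enumerate}
\item Every adapted $K\in D(Y_N)$ is transverse, and $\DD K$ is
$\ff$-definable.
\item Every adapted $K\in D(Y_N^b)$ lies in the triangulated
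subcategory generated by the restrictions of objects of $D_\ff(Y_N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\nu$, for all $Y$ and $h$ at once. If $\nu=0$,
then $K=0$. Let $\nu\ge1$. We treat both parts together. For (2), all
spaces over $B$ are to be replaced by their fibers over $b$.

The \'etale coordinates show that the reduction map
$\rho:Y_N\to Y_k$ is a trivial bundle, with fiber
$B\times\Aff^{m(N-1)}$. In a subscript, a subset of the base of a map
will stand for its inverse image. Let $Z\subset Y$ be the zero scheme
of $h|_{t=0}$. Both conclusions pass to cones, so it suffices to
prove them for $K_{Y\setminus Z}$ and for $K_Z$.

\emph{The open part.} A line in a geometric fiber of $\rho$ lifts to
a point $y\in Y(\OO(R))$ with constant reduction. If the fiber lies
over $Y\setminus Z$, then $h(y)$ is a unit. So
$K_{Y\setminus Z}=\rho^*L$ for some $L\in D(Y_k)$, by
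Lemma~\ref{lem:bundle}(2). An object of this form is transverse by
(T3) and (T4), and its dual has the same form. It is basic, with
respect to the equations of $Y$ and the coordinates of the ambient
affine space. In the situation of (2), the same $L$ defines an
extension to $Y_N$.

\emph{The closed part.} By Lemma~\ref{lem:resolution}, $K_Z$ lies in
the triangulated subcategory generated by finitely many objects
\[
K\otimes\rho^*g_!\Lambda=q_!q^*K.
\]
Here $g:Y'\to Z$ is proper, $Y'$ is smooth, and
$q:Y'_k\times_{Y_k}Y_N\to Y_N$ is the projection, which is proper. It
suffices to treat one such object. Cover $Y'$ by finitely many affine
open sets $U_i$, each \'etale over an affine space, and put
$S_i=U_i\setminus\bigcup_{j<i}U_j$.

Fix $U=U_i$, and put $V=U\times\Aff^m$, with points $(u,v)$. Since
$\epsilon$ is \'etale, there is a unique homomorphism
$\theta^*:\mathcal O(Y)\to\mathcal O(V)[[t]]$ such that
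\[
\theta^*\equiv g^*\bmod t,\qquad
\theta^*\epsilon=g^*\epsilon+tv.
\]
It induces maps $\theta:V(\OO(R))\to Y(\OO(R))$, and a morphism
$\theta:V_N\to Y_N$ that is given by polynomials. The latter is the
composite of $q$ with
\[
a:V_N\to U_k\times_{Y_k}Y_N,\qquad
(u,v)\mapsto(u\bmod t,\ \theta(u,v)).
\]
The map $a$ is a trivial bundle. Indeed, given $(\bar u,y)$, the
lifts $u\in U_N$ of $\bar u$ are parameterized by the coefficients of
$t,\dots,t^{N-1}$ in the \'etale coordinates of $U$. Given $u$, the
equation $\theta(u,v)=y$ says that $tv=\epsilon(y)-\epsilon(g(u))$.
It determines $v$ modulo $t^{N-1}$ and leaves the last coefficients
of $v$ free.

Since $g$ factors through $Z$, we have $\theta^*h=th_1$ with
$h_1\in\mathcal O(V)[[t]]$. Let $h'\in\mathcal O(V)[t]$ be congruent
to $h_1$ modulo $t^N$. We claim that $\theta^*K$ is adapted to
$(h',\nu-1)$. The first condition is clear. Let $y'\in V(\OO(R))$
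have constant reduction, with $h'(y')$ steady. If
$\ord h'(y')\ge\nu-1$, then the pullback of $\theta^*K$ along $y'$ is
zero. Otherwise $h(\theta y')=th_1(y')$ is steady, and $\theta y'$
has constant reduction, so the pullback is constant. This proves the
claim, and the induction hypothesis applies to $\theta^*K$.

For any object $L$ on $Y'_k\times_{Y_k}Y_N$, the object $q_!L$ is an
iterated extension of the objects $q_!(L_{S_i})$. By (D2),
\begin{equation}\label{eq:pieces}
q_!(L_{S_i})\cong\theta_!\bigl((a^!L)_{S_i}\bigr),
\end{equation}
where $a$ and $\theta$ are formed with $U_i$, and $L$ is first
restricted to the open set over $U_i$. The functor
$\theta_!((\cdot)_{S_i})$ commutes with restriction to fibers. It
preserves definability, for a larger set of polynomials, by
Example~\ref{ex:basic} and Corollary~\ref{cor:push}(1).

In the situation of (1), each $\theta^*K$ is transverse. So $q^*K$ is
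transverse by (T3) and (T1), and $q_!q^*K$ is transverse by (T2).
Take $L=\DD q^*K$ in \eqref{eq:pieces}. Then $a^!L=\DD\theta^*K$ is
definable by induction, and hence so is $q_!L=\DD q_!q^*K$.

In the situation of (2), take $L=q^*K$. Then $a^!L$ is a twist and
shift of $\theta^*K$, which by induction is generated by restrictions
of definable objects. By \eqref{eq:pieces}, the same is true of
$q_!q^*K$.

Only finitely many $V$, $\theta$ and $h'$ have occurred, and they
depend neither on $O$ nor on $K$. So one set $\ff$ and one bound on
$p$ serve for all $K$.
\end{proof}

\subsection{Restriction to a fiber}

\begin{theorem}\label{thm:duality}
Let $X$ be an affine scheme of finite type over $\ZZ[t]$, and let
$N\ge1$. For every $\ff$ there is $\ff'\supset\ff$ such that the
following hold for large $p$.
\begin{enumerate}
\item Every $K\in D_\ff(X_N)$ is transverse, and $\DD K$ is
$\ff'$-definable.
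\item Restriction $D_\ff(X_N)\to D_\ff(X_N^b)$ is fully faithful.
\item Every object of $D_\ff(X_N^b)$ is the restriction of an object
of $D_{\ff'}(X_N)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Direct image by a closed embedding is fully faithful and commutes
with $\DD$, so we may assume that $X=\Aff^n$. (In (3), one restricts
the extension to $X_N$ afterwards.) Let $h$ be the product of the
nonzero members of $\ff$, and let $d$ be its total degree in
$x_1,\dots,x_n$. Let $c\in\ZZ[t]$ be a nonzero coefficient of a
monomial of degree $d$ in $h$. Put $\nu=N(d+1)+\ord_tc$. For
$\alpha\in\{0,\dots,d\}^n$, put
\[
h_\alpha(x)=h(x+t^N\alpha),\qquad
\Omega_\alpha=\{h_\alpha\not\equiv0\bmod t^\nu\}\subset\OO_\nu^n.
\]
These open sets cover $\OO_\nu^n$ for large $p$. Indeed, let
$x\in\OO(\kappa)^n$ lift a geometric point. One coefficient of the
polynomial $v\mapsto h(x+t^Nv)$ is $t^{Nd}c$, so the least order
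$\mu$ of a coefficient is less than $\nu$. After division by $t^\mu$,
its reduction is a nonzero polynomial of degree at most $d$. When
$p>d$, this cannot vanish at every $\alpha$. Order the indices, and
put $S_\alpha=\Omega_\alpha\setminus
\bigcup_{\beta<\alpha}\Omega_\beta$.

Let $K$ be $\ff$-definable, either on $\OO_N^n$ or on a fiber, and
let $\tilde K$ be its pullback to level $\nu$. Then
$\tilde K_{\Omega_\alpha}$ is adapted to $(h_\alpha,\nu)$. To see
this, let $h_\alpha(x)$ be steady. If its order is at least $\nu$,
the line $x$ misses $\Omega_\alpha$. Otherwise $x$ lies in
$\Omega_\alpha$, and $x+t^N\alpha$ is an $\ff$-line with the same
reduction modulo $t^N$ as $x$.

(1) By Proposition~\ref{prop:dilate}(1), applied at level $\nu$, the
object $\tilde K$ is transverse on each $\Omega_\alpha$. So $K$ is
transverse. Moreover $\DD\tilde K$ is an iterated extension of the
objects
$(\DD\tilde K)_{S_\alpha}=(\DD(\tilde K_{\Omega_\alpha}))_{S_\alpha}$,
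which are definable. Since $\DD\tilde K$ is a twist and shift of the
pullback of $\DD K$, the latter is definable.

(2) Let $K,L\in D_\ff(\OO_N^n)$, and let $\pi$ be the projection to
$B$. By biduality,
\[
\Hom(K,L)=\Hom(K\otimes\DD L,\pi^!\Lambda)=\Hom(C,\Lambda),\qquad
C=\pi_!(K\otimes\DD L).
\]
Since $L$ is transverse, the same computation on the fiber identifies
$\Hom(K^b,L^b)$ with $\Hom(C^b,\Lambda)$, compatibly with
restriction. By (1) and Corollary~\ref{cor:push}(2), $C$ is constant.
So $\Hom(C,\Lambda)\to\Hom(C^b,\Lambda)$ is bijective by
Lemma~\ref{lem:bundle}(1).

(3) Now let $K$ live on the fiber. By
Proposition~\ref{prop:dilate}(2), the objects $\tilde K_{S_\alpha}$
lie in the triangulated subcategory generated by the restrictions of
objects of $D_\bg(\OO_\nu^n)$, for a set $\bg$ that does not depend
on $K$. So does $\tilde K$. By (2), applied to $\bg$ and $\nu$, these
restrictions already form a triangulated subcategory. Hence
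$\tilde K\cong L^b$ with $L\in D_\bg(\OO_\nu^n)$. The direct image of
$L$ with compact supports on $\OO_N^n$ is definable by
Corollary~\ref{cor:push}(1). By (D2), it restricts to a twist and
shift of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, parts (1)--(3)]
Take $\ff'$ from Theorem~\ref{thm:duality}, and apply part (2) of
that theorem to $\ff'$. Restriction is an equivalence from
$D_{\ff'}(X_N)$ to a full subcategory of $D(X_N^b)$ that contains
$D_\ff(X_N^b)$. Let $\cT$ be its inverse, followed by restriction to
the other fiber. It is fully faithful and triangulated, and (1) and
(2) follow from the construction.

The operations $\otimes$, $g^*$, $g_!$ and $\DD$ preserve
definability over $B$, and on definable objects they commute with
restriction to the fibers. For $g_!$ this is
Corollary~\ref{cor:push}(1) and base change. For $\DD$ it is
Theorem~\ref{thm:duality}(1). The same then holds for
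\[
g_*=\DD g_!\DD,\qquad g^!=\DD g^*\DD,\qquad
\cHom(K,L)=\DD(K\otimes\DD L).
\]
So all these operations commute with $\cT$. Finally, $\cT$ preserves
$R\Gamma_c$ by Corollary~\ref{cor:push}(2), and $R\Gamma$ by duality.
\end{proof}

\subsection{Perverse sheaves}\label{sec:perverse}

Here $\Lambda$ is $\FF_\ell$ or $\Ql$, and $p$ is large. We fix $X$,
$N$ and $\ff$, and ``definable'' refers to a set of polynomials that
depends only on them. The cohomology sheaves and the ordinary
truncations of a definable object are definable, and they commute
with restriction. By the \emph{support} of an object we mean the
closure of the set where its stalk is nonzero.

\begin{lemma}\label{lem:support}
Let $K\in D(X_N)$ be definable, with support $Z$. Then $\Lambda_Z$ is
definable, $Z^b$ is the support of $K^b$, and $\dim Z^0=\dim Z^1$.
\end{lemma}

\begin{proof}
The germ of the identity of $K$ at a point is zero exactly when $K$
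vanishes near that point. So $Z$ is the set where $\cHom(K,K)$ has
nonzero stalk. This object is definable, and it restricts to
$\cHom(K^b,K^b)$. The first two claims follow, since a line along
which it is constant either lies in $Z$ or misses $Z$. The dimension
of $Z^b$ is half the top degree of $R\Gamma_c(Z^b)$, which does not
depend on $b$ by Corollary~\ref{cor:push}(2).
\end{proof}

\begin{lemma}\label{lem:perverse}
Let $K\in D(X_N)$ be definable. There is a morphism $A\to K$, with
$A$ definable, that restricts to ${}^p\tau^{\le0}K^b\to K^b$ for
$b=0,1$.
\end{lemma}

\begin{proof}
We use induction on the common dimension $d$ of the supports of $K^0$
and $K^1$. If these are empty, take $A=0$. Otherwise let $Z'$ be the
support of the definable sheaf
\[
\bigoplus_i\ \bigoplus_{r\ne-2d}\cH^r(\DD\cH^iK),
\]
and let $j:U\to X_N$ be its complement. By Lemma~\ref{lem:support},
$Z'^b$ is given by the same formula for $K^b$. Near the generic point
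of a component of dimension $d$, the support of $K^b$ is smooth and
the sheaves $\cH^iK^b$ are lisse on it. So $\dim Z'^b<d$.

On $U^b$, both $(\cH^iK^b)[d]$ and its dual are sheaves placed in
degree $-d$, with supports of dimension at most $d$. So
$(\cH^iK^b)[d]$ is perverse there, and
${}^p\tau^{\le0}K^b=\tau^{\le-d}K^b$ on $U^b$. Define $L$ by the
triangle
\[
L\to K\to j_*j^*\tau^{>-d}K.
\]
Since $j_*j^*=\cHom(\Lambda_U,\cdot)$, the object $L$ is definable
and the triangle commutes with restriction. The induction hypothesis
applies to $L_{Z'}$. Taking a cone, we get a morphism $L_{Z'}\to C$
of definable objects that restricts to the truncation ${}^p\tau^{>0}$
on both fibers. Define $A$ by the triangle $A\to L\to C$. On each
fiber, this is the construction of the truncation for a glued
$t$-structure \cite[1.4.10]{BBD}. The number of steps is at most
$\dim X_N+1$, which is bounded in terms of $X$ and $N$. So one set of
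polynomials serves for all $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (4)]
The truncations have just been treated. Let $k$ be finite and
$\Lambda=\Ql$, and let $K\in D(X_N)$ be definable. Apply
Proposition~\ref{prop:join}(1) over the finite unramified extensions
of $O$. It shows that every stalk of $K^b$ at a point over a finite
extension of $k$ is isomorphic, with its Frobenius action, to a stalk
of $K^{1-b}$ over the same extension. So $K^0$ and $K^1$ satisfy the
same upper bounds on weights. The same holds for their duals.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:IH}]
Apply Theorem~\ref{thm:duality}(2), over $\bar k$ and with
coefficients $\ZZ_\ell$, to the unit object and its shifts. It says
that both restriction maps
\[
H^*(X_N\otimes\bar k,\ZZ_\ell)\to H^*(X_N^b\otimes\bar k,\ZZ_\ell)
\]
are bijective. They respect products and Frobenius.

Now let $\Lambda$ be a field. For each $d$, let $j:U_d\to X_N$ be the
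complement of the support of
$\bigoplus_{r\neq-2d}\cH^r(\DD\Lambda)$. The space $U_d^b$ is purely
of dimension $d$, and it contains the smooth locus of $X_N^b$ of that
dimension. On $U_d^b$, both $\Lambda[d]$ and its dual are
concentrated in degree $-d$, so $\Lambda[d]$ is the intersection
complex of $U_d^b$. The intersection complex of $X_N^b$, that is, the
sum of those of its irreducible components, is therefore the sum over
$d$ of the images of
\[
{}^p\cH^0(j^b_!\Lambda[d])\to{}^p\cH^0(j^b_*\Lambda[d]).
\]
The morphism $j_!\Lambda\to j_*\Lambda$ is a morphism of definable
objects over $B$, and images are computed by cones and perverse
truncations. So $\cT$ matches the two intersection complexes, and
their cohomology agrees by Theorem~\ref{thm:main}(3).
\end{proof}

\section{Affine Springer Fibers}\label{sec:springer}

\subsection{Schubert cells}

We use the following theorem of Bando \cite[\S\S2.3 and 3]{Ba}: for
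$\cP=L^+G$ or $I$, the \'etale quotient $LG/\cP$ is an increasing
union of closed subspaces that are proper over $B$. Its fibers at $0$
and $1$ are the perfected classical affine Grassmannian or affine
flag variety, and the Witt vector one.

The Schubert cells are described as they are over a field. Let $w$
lie in the extended affine Weyl group. If $\cP=L^+G$, assume that $w$
has minimal length in its coset modulo the finite Weyl group.
Represent $w$ by $\dot w=\dot v\,t^\lambda$, where $\lambda$ is a
cocharacter and $\dot v$ lies in a fixed set of representatives in
$G(\ZZ)$ for the finite Weyl group. Put $C_w=I\dot w\cP/\cP$.

A reduced expression for $w$ gives a Demazure space, which is an
iterated $\mathbb P^1$-bundle over $B$ and so maps properly to
$LG/\cP$. By the Bruhat decomposition over the discrete valuation
rings $\OO(\kappa)$, the image is the union of the cells $C_{w'}$
with $w'\le w$. The inverse image of $C_w$ is the open cell, and it
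maps to $C_w$ bijectively on geometric points. So $C_w$ is locally
closed, and it is isomorphic to the open cell, because a universal
homeomorphism of perfect schemes is an isomorphism
\cite[Lemma~3.8]{BS}. In other words, the orbit map identifies $C_w$
with a product of the sets $\{u_\alpha([x]t^i)\}$. The product is
over the affine roots $(\alpha,i)$ that occur in $I$ but not in
$\dot wI\dot w^{-1}$.

The roots $\alpha$ that occur here lie in an open half-space, and
hence in some positive system. Let $U\cong\Aff^r$ be the
corresponding maximal unipotent subgroup, with its root coordinates.
The group $H=I\cap L^+U$ and the stabilizer
$H'=H\cap\dot w\cP\dot w^{-1}$ are given by lower bounds on the
orders of these coordinates. For large $N$, the group $H'$ contains
the kernel of $L^+U\to U_N$. Let $H_N$ and $H'_N$ be the images of
$H$ and $H'$ in $U_N$. The product above is a section of the orbit
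map, so $H_N\cong C_w\times_BH'_N$. Thus
\begin{equation*}
H_N\to C_w,\qquad u\mapsto u\dot w\cP,
\end{equation*}
is a trivial bundle.

\subsection{The comparison}

\begin{proof}[Proof of Theorem~\ref{thm:springer}]
Let $\ff_0$ be the set of polynomials on $V\times\Aff^r$ that
consists of the coordinates of $u$ and the coordinates of
$(u\dot v)^{-1}\gamma$. Here $u$ is read as a point of $U$, and we
let $U$ and $\dot v$ run through their finitely many values. Let
$\ff_1$ be obtained from $\ff_0$ by eliminating the $r$ coordinates
of $u$, and put $\ff=\ff_1^+$. None of these sets involves $t$. Part
(1) is Proposition~\ref{prop:join}(1), for $\ff$ or for any larger
set.

Let $\gamma^0$ and $\gamma^1$ have the same $\ff$-type, and join them
by an $\ff_1$-section $\gamma$. The condition $g^{-1}\gamma\in\cV$
defines a closed subspace $\cX_\gamma\subset LG/\cP$, whose fibers at
$0$ and $1$ are $\cX_{\gamma^0}$ and $\cX_{\gamma^1}$. Let $\pi$ be
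the projection to $B$.

Fix a cell $C_w$, and take $N$ large. Consider the closed set
\[
Z=\{(\gamma',u)\in V_N\times_BU_N\mid u\in H_N,\
(u\dot v)^{-1}\gamma'\in t^\lambda\cV\}.
\]
The lattice $t^\lambda\cV$ is again spanned by powers of $t$ times
the $e_j$. So $Z$ is given by lower bounds on the orders of members
of $\ff_0$, and $\Lambda_Z$ is $\ff_0$-definable, whatever $w$, $\cV$
and $N$ may be. By Theorem~\ref{thm:elim}, its direct image with
compact supports on $V_N$ is $\ff_1$-definable. The pullback of that
direct image along $\gamma$ is therefore constant. By (D2), this
pullback is a twist and shift of
$\pi_!\Lambda_{\cX_\gamma\cap C_w}$.

It follows that $\pi_!\Lambda_{\cX_\gamma\cap S}$ is an iterated
extension of constant objects, and so is constant. Since $S$ is
proper over $B$, the two restriction maps
\[
R\Gamma(\cX_{\gamma^0}\cap S)\longleftarrow
R\Gamma(\cX_\gamma\cap S)\longrightarrow
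R\Gamma(\cX_{\gamma^1}\cap S)
\]
are isomorphisms. As restriction maps, they respect cup products and
inclusions $S\subset S'$. The statement on homology follows by taking
duals and passing to the limit over $S$.
\end{proof}

\section{Additive Characters}\label{sec:exp}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
We first join $\cL^0$ to $\cL^1$. The $W_O(R)$-linear map
\[
W_O(R)[t]/t^N\to W_O(R)/\varpi^N,\qquad
t^i\mapsto[\xi]^{N-1-i}\varpi^i\quad(0\le i<N),
\]
kills the multiples of $\varpi-[\xi]t$. So it defines a morphism
$\lambda:\OO_N\to\OO_N^1$ that is additive on the fibers over $B$.
Put $\cL=\lambda^*\cL^1$. This is a multiplicative local system of
rank one, and its restrictions at $0$ and $1$ are $\cL^0$ and
$\cL^1$. On the subgroup of elements $[w]t^{N-1}$, it is a nontrivial
Artin--Schreier sheaf in $w$ that does not depend on $\xi$.

By Corollary~\ref{cor:push}(1), the object
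$K=h_!\Lambda\in D(\OO_N)$ is definable, for a set that does not
depend on $N$. The groups in the theorem are the stalks at $0$ and
$1$ of the cohomology sheaves of $\pi_!(K\otimes\cL)$, where
$\pi:\OO_N\to B$ is the projection. We claim that these sheaves are
lisse.

We may work over $\bar k$. Apply the proof of Theorem~\ref{thm:elim}
with $n=0$ and $R=\bar k[\xi]^\perf$. By successive open and closed
decompositions, it divides $\OO_N$ into finitely many pieces. A piece
is either the image of a section $c$, on which $K$ is constant, or a
set
\[
\Bigl\{c+\sum_{i=j}^{N-1}[w_i]t^i\Bigm|w_j\in U\Bigr\},
\]
on which $K$ is pulled back from $U$. In the second case, if $j<N-1$,
the direct image of $K\otimes\cL$ along the variable $w_{N-1}$ is
zero. If $j=N-1$, and also in the first case, the piece contributes
the tensor product of $c^*\cL$ with a constant object. Every
contribution is thus lisse, and the claim follows.

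The cohomology sheaves are mixed, and a mixed lisse sheaf has a
weight filtration by lisse subsheaves \cite[3.3.1 and 3.4.1]{De}.
Since $B$ is connected, the stalks at $0$ and $1$ have the same
dimension and the same weights.
\end{proof}

\end{document}
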